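\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\def\la{\lambda}
\def\coeff{\Big|}
\def\bproof{\noindent{\sc Proof: }}
\def\endofproof{\hskip .1in $\diamondsuit$\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Gr}{\operatorname{Gr}}

\title{Graded $k$-Schur functions are Schubert classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
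Let $q$ be a prime power. We twist the affine Grassmannian by the Frobenius
map and prove that the classes of its Schubert varieties are the graded
$k$-Schur functions with parameter $q$. This extends Lam's theorem, which is
the case $q=1$. The twist turns Bernstein's operators into Jing's operators
and Springer's action of the symmetric group into an action of the Hecke
algebra. It also yields inequalities. At prime powers and their reciprocals
the Kostka--Foulkes polynomials are log-concave in the weight along root
directions, and the numbers of subgroups of each order in a finite abelian
$p$-group form a log-concave sequence.

\medskip\noindent{\sc R\'esum\'e.}
Soit $q$ une puissance d'un nombre premier. Nous tordons la grassmannienne
affine par le morphisme de Frobenius et montrons que ses classes de Schubert
sont les $k$-fonctions de Schur gradu\'ees de param\`etre $q$. Nous en
d\'eduisons une action de Springer de l'alg\`ebre de Hecke, ainsi que des
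in\'egalit\'es de log-concavit\'e pour les polyn\^omes de Kostka--Foulkes et
pour les nombres de sous-groupes d'un $p$-groupe ab\'elien fini.
\end{abstract}
\maketitle

\section{Introduction}

Zabrocki [Z] found one plethystic substitution which, applied to creation
operators, leads from the Schur functions to the Hall--Littlewood functions
and to several other Schur positive families. Among the families he discusses
are the atoms of Lapointe, Lascoux and Morse [LLM], which gave rise to the
theory of the $k$-Schur functions $s^{(k)}_\la[X;q]$. Schur functions are
classes of Schubert varieties, and one may ask whether their $q$-analogs are
classes of varieties too.

For $q=1$ the answer is a theorem of Lam [L]: the functions
$s^{(k)}_\la[X;1]$ are the Schubert classes in the homology of the affine
Grassmannian of $SL_{k+1}$. The parameter has no place in that theorem. It has
since been understood as a grading, on the cohomology of vector bundles over
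the flag variety [C], [BMPS1] and on modules and crystals for affine Lie
algebras [Ka], [BMP]. To our knowledge the graded functions have not been
identified with Schubert classes.

We give such an identification when $q$ is a power of a prime $p$. In
characteristic $p$, pulling back a vector bundle by the Frobenius map
multiplies its Chern roots by $q$, and this is the plethystic substitution
$X\mapsto qX$. Accordingly we replace the power series ring in the definition
of the affine Grassmannian by the skew power series ring in which
$\tau c^q=c\tau$. The lattices over this ring form a union of projective
varieties inside ordinary Grassmannians. Our main result, Theorem
\ref{main}, states that its Schubert varieties $\cX_\la$ are indexed by the
$k$-bounded partitions and have the classes
\[
\cl(\cX_\la)=s^{(k)}_\la[X;q].
\]

Section 2 fixes notation. Section 3 shows on three examples that the
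substitution of [Z] is a Frobenius twist, and builds the towers of projective
bundles used afterwards. Section 4 proves the main theorem. Section 5 shows
that the algebra of top dimensional correspondences on the twisted Springer
resolution is the centralizer algebra of a quantum group. Section 6 applies
the Hodge index theorem to obtain
\[
K_{\la\mu}(q)^2\ \ge\
K_{\la,\mu+\epsilon_i-\epsilon_j}(q)\,K_{\la,\mu-\epsilon_i+\epsilon_j}(q)
\]
whenever the three weights are partitions, and to show that the normalized
Hall--Littlewood and graded $k$-Schur polynomials are Lorentzian. These are
$q$-analogs of theorems of Huh, Matherne, M\'esz\'aros and St.~Dizier [HMMS].

All of this concerns one parameter. We do not construct varieties for the
Macdonald functions, and we do not obtain the tableau rule for the
$q,t$-Kostka coefficients that is the eventual goal of [Z]. The inequalities
are proved for $q=p^a$ with $a\in\Z$, not for all real $q$ and not
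coefficient by coefficient.

\section{Notation}

We follow [M] for symmetric functions and use plethystic notation, with
$\Omega=\sum_{i\ge0}h_i$. Inside brackets $q$ is a letter, so that
$p_i[qX]=q^ip_i[X]$ also when $q$ has a numerical value. The unit vectors of
$\Z^\ell$ are $\epsilon_1,\dots,\epsilon_\ell$.

The $q$-analog of an operator $V$ is defined in [Z] by
\[
\widetilde V^qP[X]=V^{X'}P[qX+(1-q)X']\coeff_{X'=X}.
\]
Bernstein's operator $S_m$ and its $q$-analog, which is Jing's operator [J],
are
\begin{equation}\label{ops}
S_mP[X]=P\Big[X-\frac1z\Big]\Omega[zX]\coeff_{z^m},\qquad
H^q_mP[X]=P\Big[X-\frac{1-q}z\Big]\Omega[zX]\coeff_{z^m}.
\end{equation}

A \emph{profile} is a sequence $J=(j_1\le\dots\le j_\ell)$ of integers with
$r<j_r\le\ell+1$. Set
\[
\Delta_J=\prod_{1\le r<s\le\ell}(1-y_s/y_r)\
\prod_{r=1}^{\ell}\prod_{s=j_r}^{\ell}(1-q\,y_s/y_r)^{-1},
\]
where each inverse is expanded in powers of $y_s/y_r$. For
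$\gamma\in\Z^\ell$ the \emph{Catalan function} and its Schur coefficients are
\begin{equation}\label{cat}
H^J_\gamma[X;q]=\Omega[X(y_1+\dots+y_\ell)]\,\Delta_J\coeff_{y^\gamma},
\qquad
K^J_{\la\gamma}(q)=s_\la(y_1,\dots,y_\ell)\,\Delta_J\coeff_{y^\gamma}.
\end{equation}
In terms of raising operators,
$H^J_\gamma=\prod_{s\ge j_r}(1-qR_{rs})^{-1}s_\gamma$. Raising and
straightening both move a weight up in dominance order. So for a partition
$\mu$,
\begin{equation}\label{tri}
H^J_\mu[X;q]=s_\mu[X]+\sum_{\la>\mu}K^J_{\la\mu}(q)\,s_\la[X].
\end{equation}

Let $\mu$ be a partition with at most $\ell$ parts. The profile
$j_r=\ell+1$ gives $s_\mu$. The profile $j_r=r+1$ gives the Hall--Littlewood
function $H_\mu[X;q]$ and the Kostka--Foulkes polynomials $K_{\la\mu}(q)$. If
$\mu_1\le k$, the profile
\begin{equation}\label{kprofile}
j_r=\min(r+k+1-\mu_r,\ \ell+1)
\end{equation}
gives the graded $k$-Schur function $s^{(k)}_\mu[X;q]$. We take this formula,
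proposed by Chen and Haiman [C], as the definition. Blasiak, Morse, Pun and
Summers proved that it agrees with the definition by strong tableaux [BMPS1]
and with the definition by creation operators [BMPS2].

Call $(J,\mu)$ \emph{admissible} if $\mu\in\Z_{\ge0}^\ell$ and the numbers
\[
c_r=\mu_r+j_r-r
\]
decrease weakly. The three pairs above are admissible, with $c_r$ equal to
$\mu_r+\ell+1-r$, to $\mu_r+1$, and to $\min(k+1,\mu_r+\ell+1-r)$.

Varieties are reduced and defined over $\K=\overline{\mathbb F}_p$. We use [F]
for intersection theory. Inside plethystic brackets a vector bundle stands
for the alphabet of its Chern roots. Let $\pi:\PP(\cE)\to Y$ be the bundle of
lines in a vector bundle of rank $m+1$, and let $y$ be the first Chern class
of the dual of the tautological line. By the definition of Segre classes
[F, 3.1--3.2],
\begin{equation}\label{push}
\pi_*(y^{m+i})=h_i[\cE^*],\qquad\text{that is,}\qquad
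\pi_*f(y)=f(z)\,\Omega[\cE^*/z]\coeff_{z^m}.
\end{equation}

Let $W$ be the vector space with basis $w_1,w_2,\dots$, and let $W_c$ be the
span of $w_1,\dots,w_c$. By a subbundle of $W$ we mean a subbundle of the
trivial bundle with fibre $W_c$ for some large $c$. If $Y$ is an irreducible
projective variety with such a subbundle $\cL$, set
\[
\cl(Y,\cL)=\int_Y\Omega[X\cL^*]
=\sum_{\la\vdash\dim Y}\Big(\int_Ys_\la[\cL^*]\Big)s_\la[X].
\]
For a subvariety $Y$ of the Grassmannian $\Gr(\ell,W_c)$ with its tautological
bundle we write $\cl(Y)$. The classes $s_\la[\cL^*]$ are dual to the classes
of the Schubert varieties. Thus $\cl$ is the usual identification of the Chow
group of the Grassmannian with a space of symmetric functions, and $\cl(Y)$
has integer coefficients.

Fix $n\ge2$ and let $q=p^a$ with $a\in\Z$. Define linear maps $\sigma$ and $N$
and a semilinear bijection $\Phi$ of $W$ by
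\[
\sigma w_j=w_{j+n},\qquad Nw_j=w_{j-n},\qquad
\Phi\Big(\sum a_jw_j\Big)=\sum a_j^q\,w_j,
\]
where $w_j=0$ for $j\le0$. Both $\sigma$ and $N$ commute with $\Phi$, and
$N^{-1}U=W_n\oplus\sigma U$ for every subspace $U$.

Suppose that $q\ge1$ and $\cL$ is a subbundle of $W$. Raising the coordinates
of a local basis to the power $q$ gives a subbundle $\Phi\cL$ whose fibres are
the images under $\Phi$ of those of $\cL$. It is the Frobenius pullback of
$\cL$. The pullback of a line bundle is its $q$-th power, so the splitting
principle gives
\begin{equation}\label{frob}
P[(\Phi\cL)^*]=P[q\,\cL^*]\qquad\text{for every symmetric function }P.
\end{equation}

\section{Examples}

Let $\cL\subset\cB$ be subbundles of $W$ on $Y$, with $\cB/\cL$ of rank
$m+1$. On $Y'=\PP(\cB/\cL)$ the tautological line is $\cL'/\cL$ for a
subbundle $\cL'$ of $W$. By (\ref{push}),
\begin{equation}\label{step}
\cl(Y',\cL')=\int_Y\Omega\Big[X\cL^*+\frac{\cB^*-\cL^*}{z}\Big]\,
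\Omega[zX]\coeff_{z^m}.
\end{equation}

\subsection{Schur functions}
If $\cB$ is constant, its Chern roots vanish and (\ref{step}) reads
$\cl(Y',\cL')=S_m\cl(Y,\cL)$. Iterating this step from a point gives the
Kempf--Laksov resolution of a Schubert variety.

\subsection{Hall--Littlewood functions}
Let $q\ge1$ and $m<n$, and suppose that $\cL$ is contained in
$\cB=W_{m+1}\oplus\sigma\Phi\cL$. By (\ref{frob}) the alphabet
$\cB^*-\cL^*$ equals $-(1-q)\cL^*$. Comparing (\ref{step}) with (\ref{ops}),
\[
\cl(Y',\cL')=\widetilde{S_m}^q\,\cl(Y,\cL)=H^q_m\,\cl(Y,\cL).
\]
The $q$-analog of Bernstein's operator is therefore the same geometric step,
taken inside a space that moves with the Frobenius twist of $\cL$.

\subsection{Catalan functions}
The two steps can be mixed.

\begin{prop}\label{tower}
Let $(J,\mu)$ be admissible, $n\ge c_1$ and $q=p^a$ with $a\in\Z$. There are a
smooth irreducible projective variety $Y$ of dimension $|\mu|$, subbundles
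$\cL_1\supset\dots\supset\cL_\ell\supset\cL_{\ell+1}=0$ of $W$ with successive
quotients of rank one, and a constant $C>0$ with the following property. If
$y_r=c_1\big((\cL_r/\cL_{r+1})^*\big)$, then for every polynomial $f$,
\begin{equation}\label{int}
\int_Yf(y_1,\dots,y_\ell)=C\,f\,\Delta_J\coeff_{y^\mu}.
\end{equation}
In particular $\cl(Y,\cL_1)=C\,H^J_\mu[X;q]$. If $q\ge1$, then $C=1$ and $Y$
is the variety of all flags $L_1\supset\dots\supset L_{\ell+1}=0$ with
$\dim L_r=\ell+1-r$ and
\begin{equation}\label{cond}
L_r\subset B_r:=W_{c_r}\oplus\sigma\Phi L_{j_r}\qquad(1\le r\le\ell).
\end{equation}
\end{prop}

\bproof
Suppose first that $q\ge1$. We choose $L_\ell,L_{\ell-1},\dots,L_1$ in this
order, starting from a point $Y_{\ell+1}$. Assume that $Y_{r+1}$ has been
built and carries the bundles $\cL_s$ for $s>r$. Since $j_r>r$, the bundle
$\cB_r$ is defined on $Y_{r+1}$. For $r<\ell$ we have $c_{r+1}\le c_r$ and
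$j_{r+1}\ge j_r$, so $\cL_{r+1}\subset\cB_{r+1}\subset\cB_r$. The quotient
$\cE_r=\cB_r/\cL_{r+1}$ has rank
\[
c_r+(\ell+1-j_r)-(\ell-r)=\mu_r+1.
\]
Set $Y_r=\PP(\cE_r)$, with tautological line $\cL_r/\cL_{r+1}$, and finally
$Y=Y_1$. By (\ref{frob}),
\[
\Omega[\cE_r^*/z]=\prod_{s>r}(1-y_s/z)\prod_{s\ge j_r}(1-q\,y_s/z)^{-1}.
\]
Applying (\ref{push}) for $r=1,2,\dots,\ell$ gives (\ref{int}) with $C=1$.

If $q<1$, then $\Phi\cL$ need not be a bundle, but $\Phi^{-1}\cL$ is one.
Before building $Y_r$, replace every $\cL_s$ with $s>r$ by $\Phi^{-1}\cL_s$.
The inclusions (\ref{cond}) already imposed remain true in each fibre. For the
new bundles $\Phi\cL_s$ is a subbundle, namely the old $\cL_s$, and
(\ref{frob}) holds. The construction then proceeds as before. The replacement
multiplies every $y_s$ by $q^{-1}$, so it multiplies all integrals over
$Y_{r+1}$ by the same positive constant.
\endofproof

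For $q=1$ and the profile (\ref{kprofile}) these towers are resolutions of
Bott--Samelson type, of the kind used by Magyar [Ma] to compute affine
Schubert classes. Formula (\ref{frob}) is the standard tool for computing the
classes of Ekedahl--Oort strata [EG] and of Deligne--Lusztig varieties [Ki].
Gysin formulas for Hall--Littlewood polynomials with a formal parameter
appear in [P].

\section{Twisted lattices and $k$-Schur functions}

In this section and the next, $q=p^a$ with $a\ge0$, and $n=k+1$ with $k\ge1$.
Set $\tau=\Phi^{-1}N$. This map is semilinear and surjective, and
$\ker\tau^j=W_{jn}$. Define
\[
\cG_\ell=\{L\subset W:\ \dim L=\ell,\ \tau L\subset L\}.
\]
Since $\tau$ is nilpotent on $L$, we have $L\subset W_{n\ell}$. The condition
$\tau L\subset L$ means $NL\subset\Phi L$, so $\cG_\ell$ is a closed
subvariety of $\Gr(\ell,W_{n\ell})$.

As a module over the skew power series ring with $\tau c^q=c\tau$, the space
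$W$ is $(\K((\tau))/\K[[\tau]])^n$. So $\cG_\ell$ is the set of lattices that
contain the standard lattice with codimension $\ell$. We call the family of
the $\cG_\ell$ the \emph{twisted affine Grassmannian}. For $q=1$ they are the
usual Schubert varieties that exhaust the affine Grassmannian of $SL_n$.

The \emph{pivot set} of a subspace $L$ is the set of $b\ge1$ with
$L\cap W_b\ne L\cap W_{b-1}$. The subspaces with a given pivot set form an
ordinary Schubert cell. Call a set $P=\{b_1>\dots>b_\ell\}$ of positive
integers \emph{closed} if $b\in P$ and $b>n$ imply $b-n\in P$. The pivot set
of any $L\in\cG_\ell$ is closed.

Let $P$ be closed, and call a positive integer outside $P$ a \emph{gap}. Set
\begin{equation}\label{lam}
\la_r=\#\{\text{gaps }c:\ b_r-n<c<b_r\}.
\end{equation}
The partition with parts $b_r-(\ell+1-r)$ is a $(k+1)$-core, and $\la_r$
counts the cells in its $r$-th row with hook length at most $k$. Hence
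$P\mapsto\la$ is the bijection of Lapointe and Morse [LM] from the closed sets
of size $\ell$ to the partitions $\la\subseteq(k^\ell)$. Let $C_\la$ be the
set of $L\in\cG_\ell$ with pivot set $P$. The \emph{Schubert variety}
$\cX_\la$ is the closure of $C_\la$.

\begin{thm}\label{main}
The variety $\cG_\ell$ is the disjoint union of the sets $C_\la$ for
$\la\subseteq(k^\ell)$. Each $C_\la$ is an affine space of dimension $|\la|$,
and
\[
\cl(\cX_\la)=s^{(k)}_\la[X;q].
\]
\end{thm}

For $q=1$ this is a form of Lam's theorem [L]. We work out the smallest case
before giving the proof.

\begin{ex}
Let $k=1$, $\ell=2$ and $\la=(1,1)$, so that $P=\{4,2\}$. The cell $C_{11}$
consists of the row spaces of the matrices
\[
\begin{pmatrix}u&1&0&0\\ v&0&u^q&1\end{pmatrix}.
\]
A general hyperplane of $W_4$ contains exactly one of these planes. A general
vector $(x_1,x_2,x_3,x_4)$ lies in one of them when $u^q=x_3/x_4$, which
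determines one plane with multiplicity $q$. Thus
$\cl(\cX_{11})=s_{11}+q\,s_2$. The surface $\cX_{11}$ is the cone over the
graph of the Frobenius map in $\PP^1\times\PP^1$. For $q=1$ it is the quadric
cone.
\end{ex}

\bproof (of Theorem \ref{main})
Fix a closed set $P$. A subspace $L$ with pivot set $P$ has a unique basis of
the form
\[
v_b=w_b+\sum_{\text{gaps }c<b}a_{bc}\,w_c\qquad(b\in P),
\]
and the $a_{bc}$ are coordinates on the ordinary Schubert cell. Because $P$ is
closed, the gaps in a residue class modulo $n$ are all the members of that
class from some point on. Call the smallest of them a \emph{first gap}.

The subspace $L$ lies in $\cG_\ell$ if and only if $Nv_b\in\Phi L$ for all
$b\in P$. This is no condition when $b\le n$, and then all gaps below $b$ are
first gaps. Let $b>n$. A vector of $\Phi L$ is determined by its coordinates in
the positions $P$, so the condition is
\begin{equation}\label{cell}
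Nv_b=\Phi v_{b-n}+\sum_{\text{first gaps }c,\ n<c<b}a_{bc}\,\Phi v_{c-n}.
\end{equation}
Both sides lie in $W_{b-n}$ and they agree in the positions $P$. In the
position of a gap $d<b-n$, the left side is $a_{b,d+n}$. The numbers $d+n$
obtained in this way are exactly the gaps below $b$ that are not first gaps.

So (\ref{cell}) expresses each $a_{bc}$ with $c$ not a first gap as a
polynomial in the $a_{bc'}$ with $c'$ a first gap and in the coordinates of
the $v_{b'}$ with $b'<b$. It imposes nothing else. By induction on $b$, the
set $C_\la$ is the graph of a polynomial map, whose free coordinates are the
$a_{bc}$ with $c$ a first gap. A residue class has its first gap below $b_r$
exactly when it has a gap between $b_r-n$ and $b_r$. By (\ref{lam}) there are
$|\la|$ free coordinates.

Now let $J$ be the profile (\ref{kprofile}) of $\la$, let $Y$ be the tower of
Proposition \ref{tower}, and let $\pi:Y\to\Gr(\ell,W_{n\ell})$ send a flag to
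$L_1$. We claim that $C_\la\subset\pi(Y)$. Given $L\in C_\la$, set
$L_r=L\cap W_{b_r}$. We check (\ref{cond}) in two cases.

If $b_r\le n$, then $\la_r=b_r-(\ell+1-r)$. This gives $j_r=\ell+1$ and
$c_r=b_r$, and (\ref{cond}) says that $L_r\subset W_{b_r}$.

If $b_r>n$, the interval $(b_r-n,b_r]$ contains $n-\la_r$ elements of $P$, and
the next smaller element of $P$ is $b_r-n$. This gives $j_r=r+n-\la_r\le\ell$,
$b_{j_r}=b_r-n$ and $c_r=n$. Therefore
\[
NL_r\subset\Phi L\cap W_{b_r-n}=\Phi L_{j_r},
\]
which is (\ref{cond}). The claim follows.

The variety $\pi(Y)$ is irreducible and has dimension at most
$|\la|=\dim C_\la$. Hence $\pi(Y)=\cX_\la$, and $\pi$ has some finite degree
$d$ over it. By Proposition \ref{tower},
\[
d\cdot\cl(\cX_\la)=\cl(Y,\cL_1)=s^{(k)}_\la[X;q].
\]
By (\ref{tri}) the coefficient of $s_\la$ on the right is $1$. Since
$\cl(\cX_\la)$ has integer coefficients, $d=1$.
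\endofproof

The atoms were conceived in [LLM] as the smallest positive elements of the
span of the $H_\mu[X;q]$ with $\mu_1\le k$. The next corollary gives a
geometric meaning to this space and to this minimality.

\begin{cor}
The map $\cl$ is an isomorphism from the Chow group $A_*(\cG_\ell)$ onto the
$\Z$-span of the $H_\mu[X;q]$ with $\mu\subseteq(k^\ell)$. The classes of
effective cycles are exactly the nonnegative integer combinations of the
$s^{(k)}_\la[X;q]$ with $\la\subseteq(k^\ell)$.
\end{cor}

\bproof
The cells $C_\la$ are cut out by the ordinary Schubert cells, so their
closures generate $A_*(\cG_\ell)$ [F, Example 1.9.1]. Their classes are
independent by (\ref{tri}), so $\cl$ is injective. For
$\mu\subseteq(k^\ell)$, the tower of $H_\mu[X;q]$ maps into $\cG_\ell$ by
(\ref{cond}). Hence $H_\mu[X;q]$ is an integer combination of the
$s^{(k)}_\la[X;q]$, and the transition matrix is unitriangular by (\ref{tri}).
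This proves the first statement.

Let $I$ be the group of linear maps $g$ of $W_{n\ell}$ that commute with
$\tau$ and satisfy $gw_j\in w_j+W_{j-1}$. Commuting with $\tau$ means that
$gw_j\in\sigma\Phi(gw_{j-n})+W_n$ for $j>n$. So $I$ is an affine space as a
variety, and it is a connected unipotent group. It preserves each $C_\la$.

The action on $C_\la$ is transitive. Given $L\in C_\la$, take a residue class
that meets $P$, and let $b$ be the largest element of $P$ in it. Set
$gw_{b-hn}=\tau^hv_b$ and $gw_{b+hn}=(\sigma\Phi)^hv_b$ for $h\ge0$, and set
$gw_j=w_j$ in the classes that miss $P$. Then $g\in I$, and $g$ sends the
span of the $w_b$ with $b\in P$ to $L$.

On a projective variety with an action of a connected solvable group, every
effective cycle is rationally equivalent to an invariant effective cycle [H],
[FMSS]. Here the invariant irreducible subvarieties are the $\cX_\la$.
\endofproof

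\section{Correspondences and the Hecke algebra}

Let $Y$ now be the tower of $H_{(k^\ell)}[X;q]$. It has dimension $k\ell$ and
consists of all flags with $\tau L_r\subset L_{r+1}$. The map $Y\to\cG_\ell$
is the twisted form of the Springer resolution. Set
\[
Z=\{(L_\bullet,L'_\bullet)\in Y\times Y:\ L_1=L'_1\},\qquad
\cH_\ell=A_{k\ell}(Z)\otimes\Q.
\]
Since $Y$ is smooth and projective, composition of correspondences makes
$\cH_\ell$ an algebra that acts on $A^*(Y)\otimes\Q$; see [F, Ch.~16] and
[CG, 2.7]. For $q=1$ it is a quotient of the group algebra of the symmetric
group.

For $1\le r<\ell$ let $D_r\subset Y$ be the locus where
$\tau L_r\subset L_{r+2}$. Let $Z_r\subset Z$ be the set of pairs of flags in
$D_r$ that agree except possibly in $L_{r+1}$. Recall that the Hecke algebra
has generators $T_1,\dots,T_{\ell-1}$, subject to the braid relations and to
$(T_r-q)(T_r+1)=0$.

\begin{thm}\label{hecke}
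The variety $Z$ has dimension $k\ell$. The assignment $T_r\mapsto q+[Z_r]$
defines a surjection from the Hecke algebra onto $\cH_\ell$. Its kernel is the
sum of the blocks indexed by partitions with more than $n$ rows. Consequently
\[
\cH_\ell\otimes\mathbb C\ \cong\
\operatorname{End}_{U_{\sqrt q}(\mathfrak{gl}_n)}
\big((\mathbb C^n)^{\otimes\ell}\big).
\]
\end{thm}

This is the Schur--Weyl form of the geometric Satake correspondence, with the
quantum group in place of $GL_n$. In earlier geometric constructions the
parameter comes from equivariant $K$-theory [Lu], [CG], [CK], and Elias [E]
obtained it algebraically by deforming the affine Cartan matrix. Here it comes
from the intersection numbers of ordinary cycles.

We first adapt Spaltenstein's decomposition [S]. Let $f^\nu$ be the number of
standard tableaux of shape $\nu$, and set $M=\sum(f^\nu)^2$, the sum over
$\nu\vdash\ell$ with at most $n$ rows.

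\begin{lem}\label{count}
The variety $Z$ is a union of at most $M$ irreducible sets of dimension
$k\ell$.
\end{lem}

\bproof
For a $\tau$-stable subspace $L$ put $L^j=L\cap W_{jn}$. The map $\tau$ embeds
$L^{j+1}/L^j$ in $L^j/L^{j-1}$. So the numbers $\nu'_j=\dim L^j/L^{j-1}$ are
the column lengths of a partition $\nu$ with at most $n$ rows, the \emph{type}
of $L$. A point of $Z$ gives two chains of types, that is, two standard
tableaux of one shape. Fix these tableaux. We build a point by going up along
$L_\bullet$ and then down along $L'_\bullet$.

To go up from $L$ of type $\nu$ is to choose a line in $\tau^{-1}L/L$. For
$j\ge1$ the image of $\tau^{-1}L\cap W_{jn}$ in this quotient is
$E_j=\tau^{-1}(L^{j-1})/L^j$, of dimension $n-\nu'_j$. Put $E_0=0$. The type
gains a cell in column $j$ exactly when the line lies in $E_j$ and not in
$E_{j-1}$. If this cell is in row $i$, the choices form an open subset of a
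projective space of dimension $n-i$.

To go down from $L$ of type $\nu$ is to choose a hyperplane $L^-$ of $L$ that
contains $\tau L$. The type loses a cell in column $j$ exactly when $L^-$
contains $L^{j-1}$ and not $L^j$. The space $L/(\tau L+L^{j-1})$ is the
cokernel of $\tau$ on $L/L^{j-1}$. It has the dimension of the kernel, which
is $\nu'_j$. If the cell is in row $i$, the choices form an open subset of a
projective space of dimension $i-1$.

Over a variety on which the type of $L$ is constant, the spaces
$E_j=N^{-1}\Phi L^{j-1}/L^j$ and $\Phi L/(NL+\Phi L^{j-1})$ form vector
bundles. The map $L^-\mapsto\Phi L^-$ is a universal homeomorphism of the
Grassmannian. So each stage is homeomorphic to an open subset of a projective
bundle over the previous stage, and is irreducible if it is not empty. Each
of the $\ell$ cells contributes $(n-i)+(i-1)=k$ to the dimension.
\endofproof

\bproof (of Theorem \ref{hecke})
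By Lemma \ref{count}, $\dim Z=k\ell$ and $\dim\cH_\ell\le M$.

At the $r$-th stage of the tower, $D_r$ is the subbundle
$\PP(\cB_{r+1}/\cL_{r+1})$ of $\PP(\cB_r/\cL_{r+1})$. Thus $D_r$ is the smooth
divisor on which the map of line bundles
\[
\cL_r/\cL_{r+1}\longrightarrow\cB_r/\cB_{r+1}\cong\Phi\cL_{r+1}/\Phi\cL_{r+2}
\]
vanishes, and its class is $y_r-q\,y_{r+1}$. On $D_r$ the subspace $L_{r+1}$
may be chosen freely between $L_{r+2}$ and $L_r$. Forgetting it makes $D_r$ a
$\PP^1$-bundle, whose tautological line is $\cL_{r+1}/\cL_{r+2}$. The variety
$Z_r$ is the fibre square of this bundle and has dimension $k\ell$.

Write a polynomial $f(y_1,\dots,y_\ell)$ as $f_0+y_{r+1}f_1$ with $f_0$ and
$f_1$ symmetric in $y_r,y_{r+1}$. The push-forward of $f|_{D_r}$ along the
$\PP^1$-bundle is $f_1$. Let $f^{(r)}$ be $f$ with $y_r$ and $y_{r+1}$
exchanged. Then $q+[Z_r]$ acts on $A^*(Y)\otimes\Q$ by
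\begin{equation}\label{DL}
f\longmapsto qf+(y_r-q\,y_{r+1})\,\frac{f-f^{(r)}}{y_{r+1}-y_r}.
\end{equation}
These are the Demazure--Lusztig operators, and they satisfy the relations of
the Hecke algebra [Lu].

The operators (\ref{DL}) preserve the space $U$ of polynomials of degree at
most $k$ in each variable. By the projective bundle theorem, $U$ maps
isomorphically onto $A^*(Y)\otimes\Q$. Formula (\ref{DL}) defines an action on
$U\otimes\mathbb R$ for every real $q>0$. For these $q$ the Hecke algebra is
split semisimple, and its central idempotents are rational functions of $q$
without poles [W]. Their ranks on $U$ are therefore independent of $q$.

At $q=1$ the operators permute the tensor factors of
$U=(\Q^n)^{\otimes\ell}$, so the irreducible modules that occur are those with
at most $n$ rows. The same then holds for our $q$, and the image of the Hecke
algebra in $\operatorname{End}U$ has dimension $M$. This image is contained in
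the image of $\cH_\ell$, and $\dim\cH_\ell\le M$. Hence $\cH_\ell$ acts
faithfully and the two images are equal. The last statement of the theorem is
now Jimbo's duality [Ji], which identifies this quotient of the Hecke algebra
with the centralizer of the quantum group.
\endofproof

\section{The Hodge index theorem and Kostka--Foulkes polynomials}

In this section $q=p^a$ with $a\in\Z$.

\begin{thm}\label{kostka}
Let $(J,\nu)$ be admissible and let $\la$ be a partition of $|\nu|-2$. Then
the symmetric matrix
\[
\Big(K^J_{\la,\nu-\epsilon_i-\epsilon_j}(q)\Big)_{1\le i,j\le\ell}
\]
has at most one positive eigenvalue. In particular, if
$\mu+\epsilon_i-\epsilon_j$ and $\mu-\epsilon_i+\epsilon_j$ are partitions,
then for every partition $\la$ of $|\mu|$,
\begin{equation}\label{lc}
K_{\la\mu}(q)^2\ \ge\
K_{\la,\mu+\epsilon_i-\epsilon_j}(q)\,K_{\la,\mu-\epsilon_i+\epsilon_j}(q).
\end{equation}
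\end{thm}

For $q=1$, inequality (\ref{lc}) is the log-concavity of Kostka numbers
proved in [HMMS].

\begin{ex}
Take $\mu=(3,2,1)$, which lies between $(4,2,0)$ and $(2,2,2)$. For
$\la=(4,2)$ the inequality reads $(q+q^2)^2\ge1\cdot(q^2+q^3+q^4)$. For
$\la=(6)$ it is the equality $(q^4)^2=q^2\cdot q^6$.
\end{ex}

Over the complex numbers the next lemma is due to Ross and Toma [RT]. We need
it in characteristic $p$, so we include a proof. It uses the irreducibility
argument from Jouanolou's treatment of Bertini's theorem [Jo].

\begin{lem}\label{hodge}
Let $Y$ be a smooth irreducible projective variety over $\K$, let $\cV$ be a
globally generated vector bundle on $Y$, and let $\la$ be a partition of
$\dim Y-2$. For any divisor classes $\alpha_1,\dots,\alpha_m$, the matrix
$\big(\int_Ys_\la[\cV]\,\alpha_i\alpha_j\big)$ has at most one positive
eigenvalue.
\end{lem}

\bproof
Let $\ell$ be the rank of $\cV$. We may assume that $\la$ has at most $\ell$
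parts, since otherwise $s_\la[\cV]=0$.

Let $A$ be a very ample line bundle, and let $\cV_e$ be the tensor product of
$A$ with the pullback of $\cV$ by the $p^e$-th power Frobenius map. If $\cV$
has Chern roots $x_i$, then $\cV_e$ has Chern roots $p^ex_i+c_1(A)$. So the
matrix for $\cV$ is the limit of $p^{-e|\la|}$ times the matrix for $\cV_e$.
Having at most one positive eigenvalue is a closed condition, so we may
replace $\cV$ by $\cV_e$. Then the evaluation map
\begin{equation}\label{sep}
H^0(Y,\cV)\longrightarrow\cV_x\oplus\cV_{x'}
\end{equation}
is surjective for all $x\ne x'$.

Put $t=\ell+\la_1$. Let $\Sigma$ be the set of linear maps $\K^t\to\K^\ell$
whose restriction to $\K^{\ell+i-\la'_i}$ has a kernel of dimension at least
$i$, for $1\le i\le\la_1$. It is irreducible of codimension $|\la|$
[F, Lemma A.7.2], and it is stable under $GL_\ell$. For $\phi$ in
$\Gamma=H^0(Y,\cV)^t$, let $S_\phi$ be the set of $x\in Y$ with
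$\phi(x)\in\Sigma$. By the Kempf--Laksov formula [F, Theorem 14.3], if
$S_\phi$ is empty or has dimension $2$, then $s_\la[\cV]$ is represented by a
nonnegative combination of its components.

The set $\{(x,\phi):x\in S_\phi\}$ is a locally trivial bundle over $Y$, whose
fibre is the product of $\Sigma$ and an affine space. It is irreducible of
dimension $\dim\Gamma+2$. If it does not dominate $\Gamma$, then some $S_\phi$
is empty and the matrix is zero. Otherwise its generic fibre $S$ is an
irreducible surface over the function field $F$ of $\Gamma$.

By (\ref{sep}), the set $\{(x,x',\phi):x\ne x',\ x,x'\in S_\phi\}$ is a
locally trivial bundle over the complement of the diagonal in $Y\times Y$. Its
fibre is the product of $\Sigma\times\Sigma$ and an affine space, so it is
irreducible. Hence the complement of the diagonal in $S\times_FS$ is
irreducible. It is also dense, because $S\times_FS$ has pure dimension $4$.
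Thus $S\times_FS$ is irreducible. This means that the Galois group of $F$ acts
transitively on all ordered pairs of components of $S_{\overline F}$,
including the pairs of equal components. So there is only one component.

Intersection numbers do not change when the field is extended. Our matrix is
therefore a nonnegative multiple of the intersection matrix of the $\alpha_i$
on an irreducible projective surface over $\overline F$. The Hodge index
theorem on a desingularization of this surface completes the proof.
\endofproof

\bproof (of Theorem \ref{kostka})
Let $Y$ be the tower of $(J,\nu)$. The bundle $\cL_1^*$ is a quotient of a
trivial bundle. By (\ref{int}) and (\ref{cat}),
\[
\int_Ys_\la[\cL_1^*]\,y_iy_j=C\,K^J_{\la,\nu-\epsilon_i-\epsilon_j}(q).
\]
The first statement follows from Lemma \ref{hodge}.

For the second we may assume $i\ne j$. Take the Hall--Littlewood profile and
$\nu=\mu+\epsilon_i+\epsilon_j$. This is a partition, being the
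coordinatewise maximum of $\mu+\epsilon_i-\epsilon_j$ and
$\mu-\epsilon_i+\epsilon_j$. The principal submatrix on $\{i,j\}$ has
$K_{\la\mu}(q)$ off the diagonal. Its diagonal entries are the two factors on
the right of (\ref{lc}), and they are nonnegative [M, III.6]. If (\ref{lc})
failed, this submatrix would be positive definite, which contradicts the first
statement.
\endofproof

We turn to the coefficients of monomials. We use three facts about the
Lorentzian polynomials of Br\"and\'en and Huh [BH]. First, if
$\xi_1,\dots,\xi_m$ are nef divisor classes on an irreducible projective
variety of dimension $d$ over an algebraically closed field, then
$\int(x_1\xi_1+\dots+x_m\xi_m)^d$ is Lorentzian [BH, Theorem 4.6]. Second,
partial derivatives of Lorentzian polynomials are Lorentzian. Third, if
$\sum a_\alpha x^\alpha/\alpha!$ is Lorentzian, then
$a_\alpha^2\ge a_{\alpha+\epsilon_i-\epsilon_j}a_{\alpha-\epsilon_i+\epsilon_j}$
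[BH, Proposition 4.4].

\begin{thm}\label{lor}
Let $(J,\mu)$ be admissible, and let $\sum a_\alpha x^\alpha$ be the expansion
in $m$ variables of $H^J_\mu[X;q]$ or of $\omega H^J_\mu[X;q]$. Then
$\sum a_\alpha x^\alpha/\alpha!$ is Lorentzian. This holds in particular for
the graded $k$-Schur functions, the Hall--Littlewood functions $H_\mu[X;q]$
and the $q$-Whittaker functions $\omega H_\mu[X;q]$.
\end{thm}

\bproof
Let $Y$ be the tower of $(J,\mu)$, and let $Y^{(m)}$ be the fibre product over
$Y$ of $m$ copies of $\PP(\cL_1)$. Its tautological classes
$\xi_1,\dots,\xi_m$ are pulled back from a projective space, so they are nef.
By (\ref{push}) and Proposition \ref{tower},
\[
\int_{Y^{(m)}}\prod_i\xi_i^{\ell-1+\alpha_i}
=\int_Y\prod_ih_{\alpha_i}[\cL_1^*]=C\,a_\alpha.
\]
Hence $\sum a_\alpha x^\alpha/\alpha!$ is a positive multiple of the
polynomial obtained from $\int(\sum x_i\xi_i)^{\dim Y^{(m)}}$ by
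differentiating $\ell-1$ times in each variable. For $\omega H^J_\mu$, choose
$c>\ell$ with $\cL_1\subset W_c$ and repeat the argument with the subbundle
$(W_c/\cL_1)^*$ of $W_c^*$, using $h_i[W_c/\cL_1]=e_i[\cL_1^*]$.
\endofproof

\begin{cor}
Let $G$ be a finite abelian $p$-group and let $g_i$ be the number of its
subgroups of order $p^i$. Then $g_i^2\ge g_{i-1}g_{i+1}$ for all $i$. More
generally, let $g_\alpha$ be the number of chains of subgroups
$0=G_0\subseteq\dots\subseteq G_m=G$ with $|G_i/G_{i-1}|=p^{\alpha_i}$. Then
$\sum g_\alpha x^\alpha/\alpha!$ is Lorentzian.
\end{cor}

\bproof
Let $G$ have type $\mu$. By the theory of Hall polynomials, $g_\alpha$ is the
coefficient of $x^\alpha$ in $p^{n(\mu)}H_\mu[X;1/p]$, where
$n(\mu)=\sum(i-1)\mu_i$; see [Bu2]. Apply Theorem \ref{lor} with $q=1/p$. The
first statement is the case $m=2$.
\endofproof

Butler [Bu1] proved that the sequence $g_i$ is unimodal, using the
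nonnegativity of the Kostka--Foulkes polynomials. In the present setting that
nonnegativity says that $H_\mu[X;1/p]$ is the class of an effective cycle.
Log-concavity follows because the cycle can be taken to be irreducible.

\section{Bibliography}

\begin{list}{}{\leftmargin=19mm\labelwidth=17mm\labelsep=2mm\itemsep=2pt}
\item[{[BH]}] P.~Br\"and\'en and J.~Huh, Lorentzian polynomials,
{\it Ann. of Math.} {\bf 192} (2020), 821--891.

\item[{[BMP]}] J.~Blasiak, J.~Morse and A.~Pun, Demazure crystals and the
Schur positivity of Catalan functions, arXiv:2007.04952.

\item[{[BMPS1]}] J.~Blasiak, J.~Morse, A.~Pun and D.~Summers, Catalan
functions and $k$-Schur positivity, {\it J. Amer. Math. Soc.} {\bf 32} (2019),
921--963.

\item[{[BMPS2]}] J.~Blasiak, J.~Morse, A.~Pun and D.~Summers, $k$-Schur
expansions of Catalan functions, {\it Adv. Math.} {\bf 371} (2020),
arXiv:1811.02490.

\item[{[Bu1]}] L.~M.~Butler, A unimodality result in the enumeration of
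subgroups of a finite abelian group, {\it Proc. Amer. Math. Soc.} {\bf 101}
(1987), 771--775.

\item[{[Bu2]}] L.~M.~Butler, Subgroup lattices and symmetric functions,
{\it Mem. Amer. Math. Soc.} {\bf 112} (1994), no.~539.

\item[{[C]}] L.-C.~Chen, ``Skew-linked partitions and a
representation-theoretic model for $k$-Schur functions,'' Ph.D. thesis,
University of California, Berkeley, 2010.

\item[{[CG]}] N.~Chriss and V.~Ginzburg, ``Representation Theory and Complex
Geometry,'' Birkh\"auser, 1997.

\item[{[CK]}] S.~Cautis and J.~Kamnitzer, Quantum $K$-theoretic geometric
Satake: the $SL_n$ case, {\it Compos. Math.} {\bf 154} (2018), 275--327.

\item[{[E]}] B.~Elias, Quantum Satake in type $A$. Part I,
{\it J. Comb. Algebra} {\bf 1} (2017), 63--125.

\item[{[EG]}] T.~Ekedahl and G.~van der Geer, Cycle classes of the E-O
stratification on the moduli of abelian varieties, in ``Algebra, Arithmetic,
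and Geometry,'' Vol.~I, Birkh\"auser, 2009.

\item[{[F]}] W.~Fulton, ``Intersection Theory,'' second edition, Springer,
1998.

\item[{[FMSS]}] W.~Fulton, R.~MacPherson, F.~Sottile and B.~Sturmfels,
Intersection theory on spherical varieties, {\it J. Algebraic Geom.} {\bf 4}
(1995), 181--193.

\item[{[H]}] A.~Hirschowitz, Le groupe de Chow \'equivariant,
{\it C. R. Acad. Sci. Paris} {\bf 298} (1984), 87--89.

\item[{[HMMS]}] J.~Huh, J.~Matherne, K.~M\'esz\'aros and A.~St.~Dizier,
Logarithmic concavity of Schur and related polynomials,
{\it Trans. Amer. Math. Soc.} {\bf 375} (2022), 4411--4427.

\item[{[J]}] N.~Jing, Vertex operators and Hall--Littlewood symmetric
functions, {\it Adv. Math.} {\bf 87} (1991), 226--248.

\item[{[Ji]}] M.~Jimbo, A $q$-analogue of $U(\mathfrak{gl}(N+1))$, Hecke
algebra, and the Yang--Baxter equation, {\it Lett. Math. Phys.} {\bf 11}
(1986), 247--252.

\item[{[Jo]}] J.-P.~Jouanolou, ``Th\'eor\`emes de Bertini et applications,''
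Birkh\"auser, 1983.

\item[{[Ka]}] S.~Kato, Categorification of $k$-Schur functions and refined
Macdonald positivity, arXiv:2505.23202.

\item[{[Ki]}] D.~Kim, Homology class of a Deligne--Lusztig variety and its
analogs, {\it Int. Math. Res. Not.} (2020).

\item[{[L]}] T.~Lam, Schubert polynomials for the affine Grassmannian,
{\it J. Amer. Math. Soc.} {\bf 21} (2008), 259--281.

\item[{[LLM]}] L.~Lapointe, A.~Lascoux and J.~Morse, Tableau atoms and a new
Macdonald positivity conjecture, {\it Duke Math. J.} {\bf 116} (2003),
103--146.

\item[{[LM]}] L.~Lapointe and J.~Morse, Tableaux on $k+1$-cores, reduced words
for affine permutations, and $k$-Schur expansions,
{\it J. Combin. Theory Ser. A} {\bf 112} (2005), 44--81.

\item[{[Lu]}] G.~Lusztig, Equivariant $K$-theory and representations of Hecke
algebras, {\it Proc. Amer. Math. Soc.} {\bf 94} (1985), 337--342.

\item[{[M]}] I.~G.~Macdonald, ``Symmetric Functions and Hall Polynomials,''
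second edition, Oxford Univ. Press, 1995.

\item[{[Ma]}] P.~Magyar, Notes on Schubert classes of a loop group,
arXiv:0705.3826.

\item[{[P]}] P.~Pragacz, A Gysin formula for Hall--Littlewood polynomials,
{\it Proc. Amer. Math. Soc.} {\bf 143} (2015), 4705--4711.

\item[{[RT]}] J.~Ross and M.~Toma, Hodge--Riemann relations for Schur classes
of ample vector bundles, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 56} (2023),
197--241.

\item[{[S]}] N.~Spaltenstein, The fixed point set of a unipotent
transformation on the flag manifold, {\it Indag. Math.} {\bf 38} (1976),
452--456.

\item[{[W]}] H.~Wenzl, Hecke algebras of type $A_n$ and subfactors,
{\it Invent. Math.} {\bf 92} (1988), 349--383.

\item[{[Z]}] M.~Zabrocki, $q$-Analogs of symmetric function operators,
{\it Discrete Math.} {\bf 256} (2002), 831--853.
\end{list}

\end{document}
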